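\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,array}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\proj}{{\mathrm{proj}}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{Buildings in infinite-dimensional hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We embed thick, regular, locally finite buildings equivariantly and quasi-isometrically in the infinite-dimensional real hyperbolic space. This is done for all Gromov hyperbolic right-angled buildings and all Fuchsian buildings whose chambers are not triangles; for chamber-transitive triangle buildings we find the exact condition. The embeddings come from a dilation theorem for Lorentzian modules of Hecke algebras.
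\end{abstract}

\maketitle

\section{Introduction}

Let $(W,S)$ be a Coxeter system, with $S$ finite and $W$ infinite, and let $m_{st}$ be the order of $st$. Let $\Delta$ be the set of chambers of a building of type $(W,S)$, with the gallery distance $d_\Delta$. We assume throughout that every panel of type $s$ has $q_s+1$ chambers, where $2\leq q_s<\infty$. Let $G$ be the locally compact group of type-preserving automorphisms of $\Delta$. Let $\bbH^\infty$ be the real hyperbolic space modelled on a separable Hilbert space. By a {\it hyperbolic realization} of $\Delta$ we mean a continuous isometric action of $G$ on $\bbH^\infty$, together with an equivariant map $f:\Delta\to\bbH^\infty$ such that
\[
C^{-1}d_\Delta(x,y)-C\leq d(f(x),f(y))\leq C\,d_\Delta(x,y)
\]
for some $C>0$ and all $x,y\in\Delta$.

The model case is a regular tree. Burger, Iozzi and Monod \cite{BIM} showed that, for every $\lambda>1$, its vertices can be placed equivariantly in $\bbH^\infty$ so that two vertices at distance $n$ go to points at distance $\operatorname{arcosh}(\lambda^n)$. Analogous actions of the isometry group of $\bbH^n$ are studied in \cite{MP}. The problem treated here is the existence of hyperbolic realizations for buildings of higher dimension. An obvious necessary condition is that $\Delta$ be Gromov hyperbolic. Without equivariance it is also sufficient, by \cite{BSc}. With equivariance it is not. A group with property (T) has bounded orbits in $\bbH^\infty$, by \cite{FH}, and many groups acting cocompactly on hyperbolic buildings have this property, by \cite{DJ}.

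There is a parallel problem for discrete groups. An isometric action of a finitely generated group on a real hyperbolic space is {\it convex cocompact} if its orbit maps are quasi-isometric embeddings; for infinite dimension see \cite{Xu}. It has been asked whether every Gromov hyperbolic Coxeter group is a discrete group of isometries of some $\bbH^n$, see \cite{K2}. Convex cocompact actions in finite dimension were constructed for certain lattices of Fuchsian buildings in \cite{Bou}, and for related polygons of groups in \cite{K1}. All hyperbolic right-angled Coxeter groups act convex cocompactly on pseudo-Riemannian hyperbolic spaces \cite{DGK}, but the form has in general many negative squares. We shall obtain a form with one negative square, at the cost of infinitely many positive ones.

Our construction starts from a finite amount of data. Let $M$ be a finite-dimensional module of the Hecke algebra of $\Delta$, carrying an invariant form of signature $(n,1)$. Let $\tau_w$, $w\in W$, be the standard basis of the Hecke algebra, normalized to act as $1$ on the trivial module. Attach a copy of $M$ to every chamber, and pair the copies at $x$ and $y$ by means of $\tau_w$, where $w$ is the Weyl distance from $x$ to $y$. One would expect the resulting form to have infinitely many negative squares. We show that it has only one, provided that $M$ satisfies a positivity condition for the finite standard parabolic subgroups of $W$. The proof exhausts the building by metric balls, and checks that whatever is added at a point of a sphere is positive definite and orthogonal to all that came before. In the positive definite setting there are related theorems of Bo\.zejko and Speicher \cite{BSp} for finite Coxeter groups and of Barbasch and Moy \cite{BM} for $p$-adic groups. The use of geodesics to compare subspaces attached to residues is also familiar from $p$-adic groups, see \cite{MS}.

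The lower bound for distances comes from thickness. Since $q_s>1$, the operator $\tau_s$ is a reflection followed by a contraction towards its mirror, and it increases the Lorentz norm of every time-like vector outside the mirror. Thus no discreteness has to be verified in $M$. It suffices that certain finite families of mirrors have no common point, even at infinity. This leaves enough freedom to treat all hyperbolic right-angled buildings at once.

Recall that $\Delta$ is {\it right-angled} if $m_{st}\in\{2,\infty\}$ for all $s\neq t$. It is {\it Fuchsian} if $S$ is the set of reflections in the sides of a compact Coxeter polygon in $\bbH^2$. Define angles $\theta_{st}\in(0,\pi/2]$ by $\theta_{st}=\pi/2$ if $m_{st}=2$, and by
\begin{equation}\label{E:angle}
\cos^2\theta_{st}=\frac{q_s+q_t+2\sqrt{q_sq_t}\,\cos(2\pi/m_{st})}{(q_s+1)(q_t+1)}
\end{equation}
if $3\leq m_{st}<\infty$. Theorems \ref{T:right}, \ref{T:fuchsian} and \ref{T:converse} together give our main result.

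\begin{thm}\label{T:main}
\begin{enumerate}
\item A right-angled building has a hyperbolic realization if and only if it is Gromov hyperbolic.
\item A Fuchsian building with $|S|\geq4$ has a hyperbolic realization.
\item A Fuchsian building with $S=\{r,s,t\}$ has a hyperbolic realization if
\[
\theta_{rs}+\theta_{st}+\theta_{tr}<\pi .
\]
If $G$ is transitive on chambers, this inequality is also necessary.
\end{enumerate}
\end{thm}

In particular, every Gromov hyperbolic right-angled Coxeter group acts convex cocompactly on $\bbH^\infty$ (Corollary \ref{C:coxeter}). We make no claim about the corresponding question in finite dimension.

Section 2 fixes notation and introduces Lorentz modules. The dilation theorem is proved in Section 3 and the estimate for distances in Section 4; these two sections apply to buildings of any type. Suitable modules are constructed in Section 5 for right-angled buildings, and in Section 6 for Fuchsian buildings. Section 6 ends with the list of Kac--Moody triangle buildings that have a hyperbolic realization.

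\section{Hecke algebras}

\subsection{Buildings}
Our reference is \cite{AB}. Let $l$ be the length function on $W$ and $\delta:\Delta\times\Delta\to W$ the Weyl distance, so that $d_\Delta=l\circ\delta$. A subset $J\subseteq S$ is {\it spherical} if it generates a finite group $W_J$. Residues of spherical type are finite. If $R$ is a residue and $y$ a chamber, then the projection $z=\proj_R(y)\in R$ satisfies
\begin{equation}\label{E:gate}
\delta(x,y)=\delta(x,z)\delta(z,y),\qquad d_\Delta(x,y)=d_\Delta(x,z)+d_\Delta(z,y)
\end{equation}
for all $x\in R$.

The Hecke algebra $\calH$ is the $\bbR$-algebra with generators $T_s$, $s\in S$, subject to the braid relations and to $(T_s-q_s)(T_s+1)=0$. For a reduced expression $w=s_1\cdots s_k$ put
\[
T_w=T_{s_1}\cdots T_{s_k},\qquad q_w=q_{s_1}\cdots q_{s_k},\qquad \tau_w=q_w^{-1}T_w .
\]
Then $\tau_{uw}=\tau_u\tau_w$ whenever $l(uw)=l(u)+l(w)$. The quadratic relation says that $p_s=(q_s-T_s)/(q_s+1)$ is an idempotent, and we have
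\begin{equation}\label{E:tau}
\tau_s=(1-p_s)-q_s^{-1}p_s .
\end{equation}

\begin{lemma}\label{L:sum}
For all $x,z\in\Delta$ and $w\in W$,
\[
\sum_{y:\ \delta(x,y)=w}\tau_{\delta(y,z)}=T_{w^{-1}}\,\tau_{\delta(x,z)} .
\]
\end{lemma}
\begin{proof}
First let $w=s\in S$. Let $x'$ be the projection of $z$ to the $s$-panel of $x$, and let $u=\delta(x',z)$. The other $q_s$ chambers $y$ of this panel satisfy $\tau_{\delta(y,z)}=\tau_s\tau_u$. If $x=x'$, the sum is $q_s\tau_s\tau_u=T_s\tau_u$. If $x\neq x'$, it is $\tau_u+(q_s-1)\tau_s\tau_u=T_s\tau_s\tau_u$. Both values are as claimed.

If $w=w's$ with $l(w)=l(w')+1$, then every $y$ in the sum determines a unique $y'$ with $\delta(x,y')=w'$ and $\delta(y',y)=s$. The lemma follows by induction on $l(w)$.
\end{proof}

We also need the representations of the finite-dimensional Hecke algebra $\calH_{st}$ of a spherical pair $\{s,t\}$, see \cite{KS}. Its irreducible modules, over $\bbR$ or $\mathbb C$, have dimension one or two. The two-dimensional ones are given by the pairs of rank one idempotents $p_s,p_t$ with
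\begin{equation}\label{E:trace}
\operatorname{tr}(p_sp_t)=\frac{q_s+q_t+2\sqrt{q_sq_t}\,\cos(2\pi j/m_{st})}{(q_s+1)(q_t+1)},\qquad 1\leq j<\frac{m_{st}}2 .
\end{equation}
The largest of these numbers is $\cos^2\theta_{st}$.

\subsection{Lorentz modules}
In a real vector space with a symmetric bilinear form, a vector $v$ is {\it negative} if $(v,v)<0$. The space is a {\it Lorentz space} if it contains a negative vector with positive definite orthogonal complement. Every negative vector then has this property. The negative vectors form two opposite convex cones. Writing $Q(v)=-(v,v)$, we have
\begin{equation}\label{E:cs}
-(u,v)\geq Q(u)^{1/2}Q(v)^{1/2}
\end{equation}
for $u,v$ in the same cone. The vectors of one cone with $Q(v)=1$ form a hyperbolic space, in which $\cosh d(u,v)=-(u,v)$.

For an $\calH$-module $M$ and $J\subseteq S$ put
\[
M^J=\sum_{s\in J}p_sM .
\]

\begin{definition}\normalfont
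A {\it Lorentz module} is a finite-dimensional Lorentz space $M$ with an action of $\calH$, such that every $p_s$ is self-adjoint and $M^J$ is positive definite for every spherical $J$. It is {\it proper} if $M^J$ contains a negative vector for every non-spherical $J$.
\end{definition}

In a Lorentz module the adjoint of $\tau_w$ is $\tau_{w^{-1}}$, and $(M^J)^\perp$ is the common kernel of the $p_s$ with $s\in J$.

\begin{lemma}\label{L:cone}
Let $M$ be a Lorentz module. For all $m\in M$ and $s\in S$,
\[
Q(\tau_sm)=Q(m)+(1-q_s^{-2})(p_sm,p_sm)\geq Q(m).
\]
Every $\tau_w$ maps each of the two cones of negative vectors into itself.
\end{lemma}
\begin{proof}
The formula is immediate from (\ref{E:tau}). If $m$ is negative, then so is $(1-p_s)m+c\,p_sm$ for all $c\in[-1,1]$. This segment contains both $m$ and $\tau_sm$.
\end{proof}

\section{Dilation of Lorentz modules}

Fix a Lorentz module $M$. Consider the direct sum of copies of $M$ indexed by $\Delta$, and write $[x,m]$ for the vector $m$ in the copy indexed by $x$. The formula
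\[
\langle[x,m],[y,m']\rangle=(m,\tau_{\delta(x,y)}m')
\]
defines a symmetric bilinear form. Let $V$ be the quotient by its radical. The group $G$ acts on $V$ by $g[x,m]=[gx,m]$, and it preserves the form. Let $M_x\subseteq V$ be the image of the copy indexed by $x$. It is isometric to $M$. For a residue $R$ put $V_R=\sum_{x\in R}M_x$. By (\ref{E:gate}),
\begin{equation}\label{E:factor}
\langle\xi,[y,m]\rangle=\langle\xi,[z,\tau_{\delta(z,y)}m]\rangle\qquad\text{for }\xi\in V_R,\quad z=\proj_R(y).
\end{equation}
Our aim in this section is to show that $V$ is a Lorentz space.

\subsection{Spherical residues}

\begin{lemma}\label{L:local}
If $R$ is a residue of spherical type $J$, then $V_R$ is a Lorentz space.
\end{lemma}
\begin{proof}
By (\ref{E:factor}), a vector of $V_R$ orthogonal to $V_R$ is orthogonal to $V$, and hence is zero. So $V_R$ is finite-dimensional and non-degenerate. It remains to see that the form on $\bigoplus_{x\in R}M$ has exactly one negative square.

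The operators $\tau_w$, $w\in W_J$, preserve the decomposition $M=M^J\oplus(M^J)^\perp$, so the two summands can be treated separately. On $(M^J)^\perp$ these operators are the identity. The form on $\bigoplus_{x\in R}(M^J)^\perp$ is therefore the pull-back of the form on $(M^J)^\perp$ under the summation map, and it has one negative square.

Now $\bigoplus_{x\in R}M^J$ is a Euclidean space, as an orthogonal sum of Euclidean spaces. Our form is given on it by the self-adjoint block matrix $K=(\tau_{\delta(x,y)})_{x,y\in R}$. By Lemma \ref{L:sum}, the $(x,z)$ block of $K^2$ is
\[
\sum_{w\in W_J}\tau_wT_{w^{-1}}\tau_{\delta(x,z)}=D\,\tau_{\delta(x,z)},\qquad\text{where }D=\sum_{w\in W_J}q_w\tau_w\tau_w^* .
\]
The operator $D$ is positive definite on $M^J$. Letting it act diagonally, we have $K^2=DK$. Taking adjoints shows that $D$ commutes with $K$. Hence $K=KD^{-1}K$ is positive semi-definite.
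\end{proof}

\subsection{Exhaustion by balls}
Let $X$ be the Davis realization of $\Delta$. We use the following facts, see \cite{Da} or \cite[Chapter 12]{AB}. The space $X$ is CAT(0), and its apartments are convex. Each chamber is a compact subset of $X$, and a ball meets only finitely many chambers. The chambers containing a point $a\in X$ form a spherical residue $R(a)$. Each chamber has a point that lies in no other chamber. In an apartment the walls form a locally finite family, the closed half-spaces that they bound are convex, and a chamber is the intersection of the half-spaces containing it.

\begin{lemma}\label{L:segment}
Let $a\neq b$ be points of $X$, and let $y$ be a chamber containing $b$. Then the chamber $z=\proj_{R(a)}(y)$ contains an initial segment of the geodesic from $a$ to $b$.
\end{lemma}
\begin{proof}
Choose an apartment containing $y$ and $z$. Near $a$, the chamber $z$ coincides with the intersection of those half-spaces that contain $z$ and whose walls pass through $a$. These walls are walls of the residue $R(a)$, so none of them separates $y$ from its projection $z$. Each of these half-spaces therefore contains both $a$ and $b$, and by convexity it contains the geodesic.
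\end{proof}

\begin{thm}\label{T:dilation}
The space $V$ is a Lorentz space.
\end{thm}
\begin{proof}
Fix a chamber $x_0$ and a point $o\in X$ with $R(o)=\{x_0\}$. For a chamber $y$ let $\rho(y)$ be its distance from $o$. For a point $a\neq o$ let
\[
U_a=\sum_{y\in R(a),\ \rho(y)<d(o,a)}M_y ,
\]
and let $N_a$ be the orthogonal complement of $U_a$ in $V_{R(a)}$. By Lemma \ref{L:segment}, applied with $b=o$, the sum defining $U_a$ is not empty. Thus $U_a$ contains a negative vector. Lemma \ref{L:local} now shows that $N_a$ is positive definite and that
\begin{equation}\label{E:split}
V_{R(a)}=U_a\oplus N_a .
\end{equation}

Let $b\neq a$ be a point with $d(o,b)\leq d(o,a)$. We claim that $N_a$ is orthogonal to $V_{R(b)}$. Let $y\in R(b)$ and $z=\proj_{R(a)}(y)$. By the CAT(0) inequality, every interior point of the geodesic $[a,b]$ is strictly closer to $o$ than $a$ is. Hence $\rho(z)<d(o,a)$ by Lemma \ref{L:segment}, and $M_z\subseteq U_a$. So $N_a$ is orthogonal to $M_z$, and (\ref{E:factor}) shows that it is orthogonal to $M_y$. This proves the claim. It follows that the spaces $M_{x_0}=V_{R(o)}$ and $N_a$, $a\neq o$, are mutually orthogonal.

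We next show that their sum contains $M_y$ for every chamber $y$. A bounded interval contains only finitely many values of $\rho$, so we may argue by induction on $\rho(y)$. If $\rho(y)=0$, then $y=x_0$. Otherwise let $a$ be a point of $y$ closest to $o$. Then $M_y\subseteq U_a+N_a$ by (\ref{E:split}), and $U_a$ is a sum of spaces $M_{y'}$ with $\rho(y')<\rho(y)$.

Thus $V$ is the orthogonal sum of the Lorentz space $M_{x_0}$ and of positive definite spaces.
\end{proof}

\section{Growth of distances}

Choose an integer $k$ larger than the length of every element of every finite $W_J$.

\begin{lemma}\label{L:growth}
Let $M$ be a proper Lorentz module. There is $c>0$ such that
\[
Q(\tau_wm)\geq(1+c)\,Q(m)
\]
for every $w\in W$ of length $k$ and every negative $m\in M$.
\end{lemma}
\begin{proof}
There are finitely many such $w$, so we may fix one. Let $w=s_k\cdots s_1$ be a reduced expression. The set $J=\{s_1,\ldots,s_k\}$ is not spherical, by the choice of $k$. For $m\in M$ put $m_1=m$ and $m_{i+1}=\tau_{s_i}m_i$. By Lemma \ref{L:cone},
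\[
F(m):=Q(\tau_wm)-Q(m)=\sum_{i=1}^k(1-q_{s_i}^{-2})(p_{s_i}m_i,p_{s_i}m_i).
\]
Thus $F$ is a positive semi-definite quadratic form on $M$. Suppose that $F(m)=0$. Since every $q_s>1$, we get $p_{s_i}m_i=0$ for all $i$. Then all $m_i$ are equal to $m$, and $m\in(M^J)^\perp$.

As $M$ is proper, there is $u\in M^J$ with $Q(u)=1$. The linear form $m\mapsto(m,u)$ vanishes on the kernel of $F$. Since $M$ is finite-dimensional, there is $c>0$ such that $F(m)\geq c\,(m,u)^2$ for all $m$. If $m$ is negative, then $(m,u)^2\geq Q(m)$ by (\ref{E:cs}).
\end{proof}

\begin{thm}\label{T:criterion}
If $\calH$ has a proper Lorentz module, then $\Delta$ has a hyperbolic realization.
\end{thm}
\begin{proof}
Let $M$ be such a module and $V$ the Lorentz space of Theorem \ref{T:dilation}. Fix $m\in M$ with $Q(m)=1$ and put $f(x)=[x,m]$. By Lemma \ref{L:cone} we have $\langle f(x),f(y)\rangle<0$ for all $x,y$. So all $f(x)$ lie in the same cone, and $G$ acts isometrically on the corresponding hyperbolic space. The action extends to the completion. It is continuous, because every vector in $V$ has an open stabilizer. Since $V$ has countable dimension, the completion is $\bbH^\infty$, after adding a Hilbert space with trivial action if necessary.

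The map $f$ is equivariant. If $w=\delta(x,y)$, then (\ref{E:cs}) and Lemmas \ref{L:cone} and \ref{L:growth} give
\[
\cosh d(f(x),f(y))=-(m,\tau_wm)\geq Q(\tau_wm)^{1/2}\geq(1+c)^{\lfloor l(w)/k\rfloor/2}.
\]
This is the required lower bound. The distance between the images of two adjacent chambers depends only on the type of their common panel, so the upper bound follows from the triangle inequality.
\end{proof}

\section{Right-angled buildings}

In this section $\Delta$ is right-angled. An $\calH$-module is then a family of idempotents $p_s$ such that $p_s$ and $p_t$ commute whenever $m_{st}=2$. Let $E$ be the set of pairs $\{s,t\}$ with $m_{st}=\infty$. A subset of $S$ is spherical if and only if it contains no member of $E$. A {\it square} consists of two disjoint members of $E$ such that each element of the first commutes with each element of the second.

\begin{prop}\label{P:right}
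Assume that $S$ contains no square. Then there are a finite-dimensional Lorentz space $M$ and linearly independent vectors $v_{s,e}\in M$, for $e\in E$ and $s\in e$, with the following properties. Let $A_s$ be the span of the $v_{s,e}$ with $e\ni s$.
\begin{enumerate}
\item Every $A_s$ is positive definite.
\item If $m_{st}=2$, then $A_s$ is orthogonal to $A_t$.
\item If $e=\{s,t\}\in E$, then $v_{s,e}-v_{t,e}$ is negative.
\end{enumerate}
\end{prop}
\begin{proof}
We start with a negative line and no vectors, and treat the members of $E$ one at a time. Suppose that linearly independent vectors satisfying (1)--(3) have been constructed, in a Lorentz space $L$, for some members of $E$. Let $e=\{s,t\}$ be a new one. With $A_r$ referring to the vectors constructed so far, put
\[
B_s=\sum_{m_{rs}=2}A_r,\qquad B_t=\sum_{m_{rt}=2}A_r .
\]
By linear independence, $B_s\cap B_t$ is the sum of the $A_r$ with $m_{rs}=m_{rt}=2$. Any two such elements $r$ commute, since otherwise they would form a square with $e$. So $B_s\cap B_t$ is positive definite, by (1) and (2). Its orthogonal complement $B_s^\perp+B_t^\perp$ in $L$ therefore contains a negative vector. Choose $a\in B_s^\perp$ and $b\in B_t^\perp$ such that $(a-b,a-b)=-2$.

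Enlarge $L$ by two orthonormal vectors $u,u'$ orthogonal to $L$, and put
\[
v_{s,e}=a+\lambda u+u',\qquad v_{t,e}=b+\lambda u,
\]
where $\lambda>0$. The new vectors are independent modulo $L$. Property (2) is preserved, by the choice of $a$ and $b$. Their difference has square $-1$, which gives (3). The Gram determinant of the enlarged $A_s$ is $\lambda^2$ times that of the old $A_s$, plus a constant, and likewise for $A_t$. Hence (1) is preserved if $\lambda$ is large.
\end{proof}

\begin{thm}\label{T:right}
A right-angled building has a hyperbolic realization if and only if it is Gromov hyperbolic.
\end{thm}
\begin{proof}
A geodesic space that embeds quasi-isometrically in $\bbH^\infty$ is Gromov hyperbolic. Conversely, assume that $\Delta$ is Gromov hyperbolic. Its apartments are isometrically embedded, so $W$ is a hyperbolic group. A square would generate a product of two infinite dihedral groups, so $S$ contains no square.

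Take $M$ as in Proposition \ref{P:right}, and let $p_s$ be the orthogonal projection onto $A_s$. If $m_{st}=2$, then $p_sp_t=p_tp_s=0$, so $M$ is an $\calH$-module. It is a Lorentz module by (1) and (2), and it is proper by (3). Theorem \ref{T:criterion} applies.
\end{proof}

\begin{cor}\label{C:coxeter}
Every Gromov hyperbolic graph product of finitely many finite groups acts convex cocompactly on $\bbH^\infty$. In particular, so does every Gromov hyperbolic right-angled Coxeter group.
\end{cor}
\begin{proof}
Let $\Gamma$ be the graph product of non-trivial finite groups $\Gamma_s$, $s\in S$. If $\Gamma$ is hyperbolic, it does not contain $\mathbb Z^2$, so the graph has no square. Let $\Gamma'$ be the product of the groups $\Gamma_s\times\mathbb Z/2$ over the same graph. It acts simply transitively on the chambers of a right-angled building with $q_s=2|\Gamma_s|-1\geq3$, and the gallery distance is a word metric on $\Gamma'$, see \cite{Da}. By the proof of Theorem \ref{T:right}, $\Gamma'$ acts convex cocompactly on $\bbH^\infty$. The subgroup $\Gamma$ is a retract of $\Gamma'$, and hence is quasi-isometrically embedded in it.
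\end{proof}

\section{Fuchsian buildings}

In this section $\Delta$ is Fuchsian. We identify $S$ with the set of sides of the defining polygon. The non-empty spherical subsets are the single sides and the pairs of adjacent sides. The module that we use is a version of the reflection representation of \cite{CIK}. It comes from a second polygon, in which the angles $\pi/m_{st}$ are replaced by $\theta_{st}$.

\begin{thm}\label{T:fuchsian}
Assume that $|S|\geq4$, or that $|S|=3$ and the three angles $\theta_{st}$ have sum less than $\pi$. Then $\Delta$ has a hyperbolic realization.
\end{thm}
\begin{proof}
We first check that $\sum(\pi-\theta_{st})>2\pi$, where the sum is over the pairs of adjacent sides. For $|S|=3$ this is the assumption. For $|S|\geq5$ it holds because $\theta_{st}\leq\pi/2$. For $|S|=4$ it holds because a hyperbolic quadrilateral cannot have four right angles, so that some $m_{st}\geq3$ and $\theta_{st}<\pi/2$. Consequently there is a compact convex polygon $\Pi\subset\bbH^2$, with sides indexed by $S$ and with angles $\theta_{st}$, see \cite[Section 7.16]{Be}.

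Let $M=\bbR^{2,1}$, let $v_s$ be a unit normal vector to the side $s$ of $\Pi$, and let $p_s$ be the orthogonal projection onto $\bbR v_s$. Let $s$ and $t$ be adjacent. Then $v_s$ and $v_t$ span a positive definite plane, on which $\operatorname{tr}(p_sp_t)=\cos^2\theta_{st}$. The braid relation holds on this plane: by (\ref{E:trace}) if $m_{st}\geq3$, and because $p_sp_t=p_tp_s=0$ if $m_{st}=2$. On the orthogonal complement $\calH_{st}$ acts by the character $T_w\mapsto q_w$. Thus $M$ is a Lorentz module.

It remains to see that $M$ is proper. If $|S|=3$, the only non-spherical subset is $S$, and $M^S=M$. If $|S|\geq4$, every non-spherical subset contains two non-adjacent sides $s,t$. Suppose that the lines through these sides meet at a point $z$, possibly at infinity. Then $z$ lies outside $\Pi$. Let $a$ and $b$ be the endpoints of the two sides nearest to $z$. The chord $ab$ lies in $\Pi$, so it makes an angle at most $\pi/2$ with each of the two sides. The triangle $abz$ then has two angles that are at least $\pi/2$, which is impossible. So the two lines are ultraparallel, and the span of $v_s$ and $v_t$ contains a negative vector. Theorem \ref{T:criterion} applies.
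\end{proof}

For the converse we use the inequality between angles of subspaces that underlies the criteria for property (T) in \cite{DJ} and \cite{Ka}. We combine it with a theorem of Pontryagin \cite[Chapter IX]{Bog}: a bounded self-adjoint operator on the complexification of a complete Lorentz space has an eigenvector $m$ with $(m,m)\leq0$. In this way the case of equality is covered too.

\begin{thm}\label{T:converse}
Assume that $|S|=3$, that the three angles $\theta_{st}$ have sum at least $\pi$, and that $G$ is transitive on chambers. Then $\Delta$ has no hyperbolic realization.
\end{thm}
\begin{proof}
Suppose that $f$ is one. The action of $G$ extends to an action by bounded linear operators on the complete Lorentz space $L$ containing $\bbH^\infty$, see \cite{BIM}. Let $B$ be the stabilizer of a chamber $x_0$, and $P_s$ the stabilizer of its $s$-panel. The groups $P_s$ generate $G$. The subspace $M=L^B$ is closed and contains $f(x_0)$, so it is a complete Lorentz space.

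Evaluation at $x_0$ identifies $M$ with the space of equivariant maps $\varphi:\Delta\to L$. On such maps $\calH$ acts by
\[
(T_s\varphi)(x)=\sum_{\delta(x,y)=s}\varphi(y).
\]
Then $1-p_s$ is the average over $P_s/B$, that is, the orthogonal projection of $M$ onto $L^{P_s}$. In particular $p_s$ is bounded and self-adjoint.

Fix $s\neq t$. The sum of the vectors $f(x)$ over the $\{s,t\}$-residue of $x_0$ is a negative vector of $M$ killed by $p_s$ and $p_t$. Its orthogonal complement is positive definite, and contains the images of $p_s$ and $p_t$. Write $|v|=(v,v)^{1/2}$ for vectors in this complement. We claim that
\begin{equation}\label{E:friedrichs}
\operatorname{Re}\,(p_sm,p_tm)\geq-\cos\theta_{st}\,|p_sm|\,|p_tm|
\end{equation}
for every $m$ in the complexification of $M$, with its hermitian form. We may assume that $m$ lies in the positive definite complement. The $\calH_{st}$-module generated by $m$ is then a finite orthogonal sum of irreducible modules. In a one-dimensional module the left-hand side of (\ref{E:friedrichs}) is non-negative. In a two-dimensional module the inequality follows from (\ref{E:trace}). Summing, and using the Cauchy--Schwarz inequality, we obtain (\ref{E:friedrichs}).

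The symmetric matrix with diagonal entries $1$ and off-diagonal entries $-\cos\theta_{st}$ is positive semi-definite. Indeed, its principal minors of size two are positive. Its determinant is
\[
-4\cos\sigma\prod_{\{s,t\}}\cos(\sigma-\theta_{st}),
\]
where $\sigma\in[\pi/2,3\pi/4]$ is half the sum of the angles, and this is non-negative. Put $A=\sum_sp_s$. It follows from (\ref{E:friedrichs}) that $(Am,Am)\geq0$ for all $m$.

By Pontryagin's theorem there is $m\neq0$ with $Am=\mu m$ and $(m,m)\leq0$. Since $|\mu|^2(m,m)=(Am,Am)\geq0$, either $\mu=0$ or $(m,m)=0$. In both cases
\[
\sum_s|p_sm|^2=(Am,m)=0 .
\]
Hence $m$ is fixed by every $P_s$, and so by $G$. Passing to the real or the imaginary part, we obtain a non-zero $G$-fixed vector $v\in L$ with $(v,v)\leq0$.

By transitivity, $(f(x),v)$ does not depend on $x$. If $v$ is negative, then $f(\Delta)$ is bounded, which is absurd. Otherwise $f(\Delta)$ lies on a horosphere. The midpoint of two points of a horosphere at distance $d$ is at distance $\log\cosh(d/2)$ from it. So $f(\Delta)$ is not quasi-convex, and this contradicts the stability of quasi-geodesics.
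\end{proof}

We finish with the building of a Kac--Moody group over the field with $q$ elements, see \cite[Chapter 8]{AB}. Here $G$ is transitive on chambers and all $q_s$ are equal to $q$. The finite values of $m_{st}$, $s\neq t$, are $2,3,4,6$, and for these $\cos^2\theta_{st}=aq/(q+1)^2$ with $a=0,1,2,3$, respectively. Three angles in $(0,\pi/2]$ with cosines $c_1,c_2,c_3$ have sum less than $\pi$ if and only if
\[
c_1^2+c_2^2+c_3^2+2c_1c_2c_3>1 .
\]
The left-hand side decreases with $q$. Evaluating it for the eleven types of compact hyperbolic triangles gives the following.

\begin{cor}
Let $\Delta$ be a Fuchsian building attached to a Kac--Moody group over the field with $q$ elements. Then $\Delta$ has a hyperbolic realization if and only if $|S|\geq4$, or $|S|=3$ and $q\leq q_0$, where $q_0$ depends on the three integers $m_{st}$ as follows.
\[
\begin{array}{c||c|c|c|c|c|c}
\text{type}&(2,4,6)&(2,6,6)&(3,3,4)&(3,3,6)&(3,4,4)&(3,4,6)\\
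\hline
q_0&2&3&2&4&4&5
\end{array}
\]
\[
\begin{array}{c||c|c|c|c|c}
\text{type}&(3,6,6)&(4,4,4)&(4,4,6)&(4,6,6)&(6,6,6)\\
\hline
q_0&5&5&7&8&9
\end{array}
\]
\end{cor}

\end{document}
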